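\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ma}{\mathcal{M}}
\newcommand{\Za}{\mathcal{Z}}
\newcommand{\pgo}{p_{\mathrm{go}}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{$L^{p}$ bounds for oscillatory integrals at arbitrary caustics}
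\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that geometrical optics does not predict the correct range of $p$ for which an oscillatory integral stays bounded in $L^{p}$ across a caustic. The prediction fails for a polynomial phase in five dimensions, and for solutions of the wave equation. We then prove that, for every smooth nondegenerate phase, at least two thirds of the predicted range is correct, and that $2/3$ is the best constant independent of the dimension. We obtain the same results for Randol's maximal function. In particular, the curvature criterion of Randol and Svensson does not extend to nonconvex hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

This article determines to what extent the $L^{p}$ norms of a high-frequency wave are controlled by the density of its rays, with no assumption on the type of caustic that the rays form.

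\subsection{Setting}

High-frequency solutions of linear hyperbolic equations are described locally by oscillatory integrals
\begin{equation}\label{eq:I}
I_{\la}a(x):=\la^{N/2}\int_{\R^{N}}e^{i\la\Phi(x,\theta)}a(x,\theta)\ud\theta\qquad(x\in\Rn,\ \la\geq1).
\end{equation}
Here $\Phi$ is a nondegenerate phase function, and $a$ is a smooth amplitude supported near a point $(x_{0},\theta_{0})$ of the critical manifold $C_{\Phi}:=\{\partial_{\theta}\Phi=0\}$. The projection $(x,\theta)\mapsto x$ of $C_{\Phi}$ has Jacobian
\[
J:=|\det\partial^{2}_{\theta\theta}\Phi|,
\]
and the image of $\{J=0\}$ is the \emph{caustic}. The functions $I_{\la}a$ are bounded in $L^{2}(\Rn)$, uniformly in $\la$, but they become large near the caustic. We write $p_{c}$ for the supremum of those $p$ for which they remain bounded in $L^{p}(\Rn)$.

There is a natural candidate for $p_{c}$. Away from the caustic, $I_{\la}a$ is asymptotically a sum of waves with amplitudes proportional to $|a|J^{-1/2}$, one for each ray. The $p$-th power of such an amplitude is integrable in $x$ when $J^{1-p/2}$ is integrable on $C_{\Phi}$. We write $\pgo$ for the supremum of the $p$ with this property, and call it the \emph{geometrical optics exponent}. It is easy to see that $p_{c}\leq\pgo$ (see Remark \ref{rem:necessary}), and the question is whether one always has
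\begin{equation}\label{eq:question}
p_{c}=\pgo.
\end{equation}

\subsection{Earlier work}

The problem of finding $p_{c}$ arose in the work of Joly, M\'etivier and Rauch \cite{JMR00} on dissipative equations such as $\Box u+|\partial_{t}u|^{m-1}\partial_{t}u=0$. Uniform $L^{p}$ bounds for linear waves are a central tool there, in deciding whether oscillations survive the passage through a caustic. They proved such bounds for an interval of exponents to the right of $2$, and in \cite{JMR97} they took up the problem for general oscillatory integrals. Comech \cite{Comech04} obtained related estimates for Fourier integral operators with caustics of corank one. For simple singularities one can also rely on normal forms, as in the work of Duistermaat \cite{Duistermaat74} and Colin de Verdi\`ere \cite{CdV77}, but no such classification exists for general caustics.

The same question has an older counterpart in Fourier analysis. For a smooth hypersurface $S\subseteq\R^{n+1}$ with Gaussian curvature $K$, and for $\psi\in C^{\infty}_{c}(S)$, Randol's maximal function is
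\begin{equation}\label{eq:Randol}
\mathcal{R}\psi(\omega):=\sup_{\la>0}\la^{n/2}\Big|\int_{S}e^{-i\la\omega\cdot z}\psi(z)\ud S(z)\Big|\qquad(\omega\in S^{n}).
\end{equation}
Randol \cite{Randol69} studied this function, in an equivalent form, for the boundary of an analytic convex body. He showed that it lies in $L^{p}(S^{n})$, for $p>2$, precisely when $K^{1-p/2}$ is integrable. Svensson \cite{Svensson71} extended the result to smooth convex bodies of finite type. So the analogue of \eqref{eq:question} holds under a convexity assumption. Without convexity, mean-square estimates are due to Varchenko \cite{Varchenko83}.

To our knowledge, \eqref{eq:question} has been neither proved nor disproved in general, and no lower bound for $p_{c}$ in terms of $\pgo$ alone has been known.

\subsection{Main results and techniques}

We first show that \eqref{eq:question} is false. By Theorem \ref{thm:counter}, the phase
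\begin{equation}\label{eq:example}
\Phi=\tfrac{1}{3}s^{3}+s|w|^{2}-y_{0}\big(s-\tfrac12|z|^{2}\big)-y'\cdot z,
\end{equation}
with $x=(y_{0},y',w)\in\R\times\R^{2}\times\R^{2}$ and $\theta=(s,z)\in\R\times\R^{2}$, satisfies
\[
p_{c}\leq\tfrac{22}{7}<\tfrac{16}{5}=\pgo.
\]
Its rays lie in the region $y_{0}\geq|w|^{2}$. They would come to a focus on the plane $y_{0}=0$, $y'=0$, but that plane lies in the shadow except at one point. The wave penetrates the shadow in a thin layer and is focused there, much as in Arago's spot. Theorem \ref{thm:wave} shows that \eqref{eq:question} also fails for the wave equation in seven space dimensions.

On the other hand, Theorem \ref{thm:main} says that
\begin{equation}\label{eq:law}
p_{c}-2\geq\tfrac{2}{3}(\pgo-2)
\end{equation}
for every smooth nondegenerate phase, in every dimension and every corank. In this range one can even take the supremum over $\la$ inside the $L^{p}$ norm. By Corollary \ref{cor:sharp}, no better bound in terms of $\pgo$ alone is possible, even for polynomial phases. Corollary \ref{cor:Randol} contains the corresponding statements for \eqref{eq:Randol}.

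To prove \eqref{eq:law}, we split the integral into wave packets at the scale $\la^{-1/3}$, on which the phase is quadratic up to a bounded error. The square function of these packets is controlled by the maximal function of the ray density $\rho$. The main observation is that the \emph{number} of packets that reach a given point is controlled by the square root of the same quantity. This leads to the pointwise bound
\[
|I_{\la}a|^{2}\lesssim\la^{\veps}(1+\Ma\rho)^{3/2},
\]
which is, in normal form, part of Proposition \ref{prop:pointwise}. The exponent $3/2$ is the source of the factor $2/3$.

Several of our tools come from elsewhere. Wave packets at the scale $\la^{-1/2}$ were used for uniform stationary phase estimates by Oh and Lee \cite{OhLee20}, following work of Alazard, Burq and Zuily \cite{ABZ17}. We count near-critical points by Yomdin's method of polynomial approximation \cite{Yomdin83}. Decompositions according to the distance to the caustic appear in \cite{Comech04}. The use of o-minimality in Appendix \ref{sec:sup} follows Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ21}.

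We do not treat the endpoint in \eqref{eq:law}, nor do we determine the least dimension in which \eqref{eq:question} fails.

\subsection{Organization of this article}

Section \ref{sec:prelim} reduces \eqref{eq:I} to a normal form and introduces the ray density and the wave packets. We prove \eqref{eq:law} in Section \ref{sec:bounds}. Section \ref{sec:counter} contains the counterexamples and the results for hypersurfaces. A lemma on suprema in $\la$ is proved in Appendix \ref{sec:sup}.

\subsection{Notation and terminology}

The closed ball in $\Rn$ with center $x$ and radius $r$ is $B(x,r)$, and $B_{r}:=B(0,r)$. The Hardy--Littlewood maximal operator is $\Ma$. For a real symmetric matrix $H$, the matrices $|H|$ and $\sgn H$ are defined by the spectral theorem. The notation $f\lesssim g$ means that $f\leq Cg$, where $C$ may depend on the phase and on exponents such as $p$ and $\veps$, but not on $x$, $r$, $\la$ or $\La$. We write $f\eqsim g$ if $f\lesssim g\lesssim f$.

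\section{Preliminaries}\label{sec:prelim}

This section sets up the objects that enter the proof of \eqref{eq:law}.

\subsection{Phase functions}

A smooth real-valued function $\Phi$, defined near $(x_{0},\theta_{0})\in\Rn\times\R^{N}$, is a \emph{nondegenerate phase function} if $\partial_{\theta}\Phi$ vanishes at this point and its differential there has rank $N$. Then $C_{\Phi}$ is a manifold of dimension $n$ near $(x_{0},\theta_{0})$. It carries the smooth positive density $\delta(\partial_{\theta}\Phi)\ud x\ud\theta$, with respect to which the projection onto $\Rn$ has Jacobian $J$.

\begin{definition}
The exponent $\pgo$ is the supremum of those $p\geq2$ for which $J^{1-p/2}$ is integrable on a neighborhood of $(x_{0},\theta_{0})$ in $C_{\Phi}$. The exponent $p_{c}$ is the supremum of those $p\geq2$ for which $(x_{0},\theta_{0})$ has a neighborhood $V$ such that $\sup_{\la\geq1}\|I_{\la}a\|_{L^{p}(\Rn)}<\infty$ for all $a\in C^{\infty}_{c}(V)$.
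\end{definition}

\begin{remark}\label{rem:necessary}
We recall why $p_{c}\leq\pgo$, although this will not be used. It is standard that $|I_{\la}a|^{2}\ud x$ converges weakly to a multiple of the projection of $|a|^{2}\delta(\partial_{\theta}\Phi)\ud x\ud\theta$. If $I_{\la}a$ is bounded in $L^{p}$ for some $p>2$, then the limit has a density in $L^{p/2}$. By Sard's theorem, $J>0$ almost everywhere on $C_{\Phi}\cap\{a\neq0\}$, and the density at $x$ is a multiple of the sum of $|a|^{2}/J$ over the points above $x$. Hence $|a|^{p}J^{1-p/2}$ is integrable on $C_{\Phi}$.
\end{remark}

We will mostly work with integrals of the form
\begin{equation}\label{eq:U}
U_{\la}b(x):=\la^{n/2}\int_{\Rn}e^{i\la(\phi(\xi)-x\cdot\xi)}b(\xi)\ud\xi.
\end{equation}
The reduction to this case is classical, cf.~\cite{Duistermaat74}. We need it in the following form.

\begin{lemma}\label{lem:normal}
Let $\Phi$ be a nondegenerate phase function. Then there is a smooth real-valued $\phi$, defined near a point $\xi_{0}\in\Rn$ and analytic if $\Phi$ is, with the following properties.
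\begin{enumerate}
\item There is a diffeomorphism from a neighborhood of $\xi_{0}$ onto a neighborhood of $(x_{0},\theta_{0})$ in $C_{\Phi}$, under which $J\eqsim|\det D^{2}\phi|$.
\item For each small ball $B$ around $\xi_{0}$, there is a neighborhood $V$ of $(x_{0},\theta_{0})$ such that the following holds. For all $a\in C^{\infty}_{c}(V)$ there exist $C\geq0$ and $(b_{j})_{j\in\Z^{n}}\subseteq C^{\infty}_{c}(B)$, with $\sum_{j}\|b_{j}\|_{C^{M}}<\infty$ for every $M$, such that
\[
|I_{\la}a(x)|\leq C+\sum_{j\in\Z^{n}}|U_{\la}b_{j}(x)|\qquad(x\in\Rn,\ \la\geq1).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\Theta(y,\theta,\xi):=\Phi(y,\theta)+\frac{R}{2}|y|^{2}+y\cdot\xi$, and consider its Hessian in $(y,\theta)$ at $(x_{0},\theta_{0})$. For $R=i$ this matrix is invertible. Indeed, if $(v,\vartheta)$ is in its kernel, then pairing with the conjugate vector and taking imaginary parts gives $v=0$, and nondegeneracy then gives $\vartheta=0$. So the determinant is a nonzero polynomial in $R$, and we fix a real $R$ for which it does not vanish.

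For $\xi$ near $\xi_{0}:=-\partial_{x}\Phi(x_{0},\theta_{0})-Rx_{0}$, the function $\Theta(\cdot,\cdot,\xi)$ has a unique critical point $(y(\xi),\theta(\xi))\in C_{\Phi}$ near $(x_{0},\theta_{0})$. Let $\phi(\xi)$ be the critical value. The map $\xi\mapsto(y(\xi),\theta(\xi))$ has the smooth inverse $(y,\theta)\mapsto-\partial_{y}\Phi-Ry$, and $y(\xi)=\nabla\phi(\xi)$. This proves (1).

By Fourier inversion,
\[
e^{i\la R|x|^{2}/2}I_{\la}a(x)=\frac{\la^{n/2}}{(2\pi)^{n}}\int e^{-i\la x\cdot\xi}F_{\la}(\xi)\ud\xi,\qquad F_{\la}:=\la^{\frac{n+N}{2}}\iint e^{i\la\Theta}a\ud y\ud\theta.
\]
Let $\chi_{1},\chi_{2}\in C^{\infty}_{c}(B)$ be such that $\chi_{1}=1$ near $\xi_{0}$ and $\chi_{1}\chi_{2}=\chi_{1}$. If $V$ is small, then $(1-\chi_{1})F_{\la}$ decays rapidly in $\la$ and $\xi$, by integration by parts. By stationary phase with parameters \cite[Section 7.7]{Hormander90}, the functions $\chi_{1}e^{-i\la\phi}F_{\la}$ form a bounded subset of $C^{\infty}_{c}(B)$. Expand them as $\sum_{j}c_{j}(\la)\chi_{2}(\xi)e^{ij\cdot\xi}$. Then $\sup_{\la}|c_{j}(\la)|$ decays rapidly in $j$, and we may take $b_{j}(\xi):=\sup_{\la}|c_{j}(\la)|\,\chi_{2}(\xi)e^{ij\cdot\xi}$.
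\end{proof}

\subsection{Near-critical points}\label{subsec:count}

From here until the end of the proof of Proposition \ref{prop:model}, we fix a real-valued $\phi\in C^{\infty}(\Rn)$ and a $\gamma>0$ such that
\begin{equation}\label{eq:hyp}
\int_{B_{2}}J(\xi)^{-\gamma}\ud\xi<\infty,\qquad\text{where now }J:=|\det D^{2}\phi|.
\end{equation}
Let $\sigma_{1}(\xi)\leq\dots\leq\sigma_{n}(\xi)$ be the singular values of $D^{2}\phi(\xi)$, and set $\sigma_{n+1}:=\infty$. The next lemma says that near-critical points at which the Hessian has at most $k$ small singular values form an essentially $k$-dimensional set.

\begin{lemma}\label{lem:count}
There is an $L\geq2$ such that, for all $\veps>0$, $0\leq k\leq n$, $0<r\leq1$ and $x\in\Rn$, the set
\[
Z_{k}(x,r):=\{\xi\in B_{2}\mid|\nabla\phi(\xi)-x|\leq r^{2},\ \sigma_{k+1}(\xi)\geq Lr\}
\]
can be covered by $O(r^{-k-\veps})$ balls of radius $r$. The implicit constant is independent of $x$ and $r$.
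\end{lemma}
\begin{proof}
We may suppose that $\ell:=n-k\geq1$, that $\veps<1$ and that $r$ is small. Cover $B_{2}$ by $O(r^{-\veps})$ balls $B$ of radius $r^{\veps/n}$, and fix one of them. Let $P$ be the Taylor polynomial of $\nabla\phi-x$ at its center, of a degree $m=m(n,\veps)$ so large that $\|\nabla\phi-x-P\|_{C^{2}(2B)}\leq r^{2}$.

Let $\xi\in Z_{k}(x,r)\cap B$. The singular values $s_{1}\geq\dots\geq s_{n}$ of $DP(\xi)$ satisfy $s_{\ell}\geq Lr/2$. Choose an $\ell\times\ell$ submatrix $A$ of $DP(\xi)$ with maximal $|\det A|$. Let $P'$ consist of the components of $P$ corresponding to its rows, and write $\eta=(\eta',\eta'')\in\R^{\ell}\times\R^{k}$, where $\eta'$ corresponds to its columns. For each $i$, the largest $i\times i$ minor of $DP(\xi)$ is comparable to $s_{1}\cdots s_{i}$. So Cramer's rule shows that $\|A^{-1}\|\lesssim(Lr)^{-1}$, and that the entries of $A^{-1}DP'(\xi)$ are at most $1$ in absolute value. Hence $G:=A^{-1}P'$ satisfies
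\[
|G(\xi)|\lesssim r/L,\quad\partial_{\eta'}G(\xi)=I,\quad\|\partial_{\eta''}G(\xi)\|\leq n,\quad\sup_{2B}\|D^{2}G\|\lesssim(Lr)^{-1},
\]
with constants depending only on $n$ and $\|\phi\|_{C^{3}(B_{4})}$.

Choose $\eta''\in r\Z^{k}$ with $|\eta''-\xi''|\leq\sqrt{n}\,r$. If $L$ is large, then $\eta'\mapsto\eta'-G(\eta',\eta'')$ maps the ball $\{|\eta'-\xi'|\leq2n^{2}r\}$ into itself, with derivative of norm at most $1/2$. Its fixed point is a nondegenerate zero of $P'(\cdot,\eta'')$, and the corresponding point $(\eta',\eta'')$ lies within $O(r)$ of $\xi$.

There are $O(r^{-k})$ choices for the rows, the columns and $\eta''$. By B\'ezout's theorem, each choice yields at most $m^{\ell}$ nondegenerate zeros. So $Z_{k}(x,r)\cap B$ is covered by $O(r^{-k})$ balls of radius $r$.
\end{proof}

\subsection{The ray density}

For $x\in\Rn$, let $\Gamma(x):=\{\xi\in B_{2}\mid\nabla\phi(\xi)=x\}$. The number of rays and the ray density at $x$ are
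\[
\nu(x):=\#\Gamma(x)\quad\text{and}\quad\rho(x):=\sum_{\xi\in\Gamma(x)}J(\xi)^{-1}.
\]
Since $J>0$ almost everywhere on $B_{2}$, the area formula gives
\begin{equation}\label{eq:area}
\int_{E}\rho(x)\ud x=|\{\xi\in B_{2}\mid\nabla\phi(\xi)\in E\}|
\end{equation}
for Borel sets $E\subseteq\Rn$. We measure the distance to the caustic by
\[
d(x):=\min\Big(1,\inf_{\xi\in B_{2}}\big(|\nabla\phi(\xi)-x|+J(\xi)\big)\Big).
\]

\begin{lemma}\label{lem:density}
One has $|\{d\leq\delta\}|\lesssim\delta^{1/2}$ for $0<\delta<1$. Moreover, $\nu\rho\in L^{s}(\Rn)$, and hence $\rho\in L^{s}(\Rn)$, for all $1\leq s<1+\gamma$.
\end{lemma}
\begin{proof}
Cover $B_{2}$ by $O(\delta^{-n/2})$ balls $B(\zeta,\delta^{1/2})$ with $\zeta\in B_{2}$. If $d(x)\leq\delta$, then one of them contains a $\xi$ with $|\nabla\phi(\xi)-x|+J(\xi)\leq\delta$. In that case $J(\zeta)\lesssim\delta^{1/2}$, and $x$ lies within $O(\delta)$ of $\nabla\phi(\zeta)+D^{2}\phi(\zeta)B_{\delta^{1/2}}$. The set of such $x$ has measure at most a multiple of
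\[
\prod_{i=1}^{n}(\delta^{1/2}\sigma_{i}(\zeta)+\delta)\lesssim\delta^{n/2}(J(\zeta)+\delta^{1/2})\lesssim\delta^{(n+1)/2}.
\]
Summing over $\zeta$ proves the first statement.

Next, suppose that $d(x)>0$. On $\Gamma(x)$ one has $\sigma_{1}\gtrsim J\geq d(x)$. By Taylor's theorem, distinct points of $\Gamma(x)$ are therefore at distance $\gtrsim d(x)$. Also, $\Gamma(x)\subseteq Z_{0}(x,cd(x))$ for a small $c>0$. Lemma \ref{lem:count} now gives $\nu\lesssim d^{-\veps}$ for every $\veps>0$. Since $\nu$ has compact support, the first statement shows that $\nu\in L^{t}(\Rn)$ for all $t<\infty$.

Finally, let $g(x):=\max_{\Gamma(x)}J^{-1}$, with $g(x):=0$ if $\Gamma(x)$ is empty. By the area formula and \eqref{eq:hyp}, $\int g^{1+\gamma}\leq\int_{B_{2}}J^{-\gamma}<\infty$. Since $\rho\leq\nu\rho\leq\nu^{2}g$, H\"older's inequality concludes the proof.
\end{proof}

\subsection{Wave packets}\label{subsec:packets}

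Until the end of the proof of Proposition \ref{prop:model}, $a\in C^{\infty}_{c}(B_{1})$ is an amplitude whose derivatives up to a sufficiently high order are bounded by $1$. This order depends only on $n$ and the exponents involved, and the implicit constants do not depend on $a$. We let $\La$ be large, and
\[
r:=\La^{-1/3},\qquad\La/2\leq\la\leq4\La.
\]

Fix $\chi\in C^{\infty}_{c}(\Rn)$ with $\sum_{j\in\Z^{n}}\chi(\cdot-j)=1$. For $\zeta\in\Za:=r\Z^{n}\cap B_{3/2}$, set $a_{\zeta}(\xi):=a(\xi)\chi((\xi-\zeta)/r)$, so that $a=\sum_{\zeta\in\Za}a_{\zeta}$. Also write
\[
x_{\zeta}:=\nabla\phi(\zeta),\quad H_{\zeta}:=D^{2}\phi(\zeta),\quad T_{\zeta}:=r(|H_{\zeta}|+r),\quad\mu_{\zeta}:=\det(|H_{\zeta}|+r)^{-1}.
\]
Note that $\#\Za\lesssim r^{-n}$ and $1\lesssim\mu_{\zeta}\leq r^{-n}$.

\begin{lemma}\label{lem:packet}
For each $M\geq0$, and for all $\zeta\in\Za$ and $x\in\Rn$,
\[
|U_{\la}a_{\zeta}(x)|\lesssim\mu_{\zeta}^{1/2}\big(1+|T_{\zeta}^{-1}(x-x_{\zeta})|\big)^{-M}.
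\]
\end{lemma}
\begin{proof}
Substitute $\xi=\zeta+rv$ and expand $\phi$ to second order at $\zeta$. Since $\la r^{3}\eqsim1$, the remainder can be absorbed into the amplitude. We obtain
\[
|U_{\la}a_{\zeta}(x)|=\la^{n/2}r^{n}|F(b)|,\qquad F(b):=\int e^{i(\frac12v\cdot Av-y\cdot v)}b(v)\ud v,
\]
where $A=\la r^{2}H_{\zeta}$ and $y=\la r(x-x_{\zeta})$, and where $b$ has support in a fixed ball and bounded derivatives.

After a rotation, $A=\diag(\alpha_{1},\dots,\alpha_{n})$. The Fourier transform of $e^{i\alpha t^{2}/2}$ has constant modulus $(2\pi/|\alpha|)^{1/2}$. So Parseval's identity, applied in the variables for which $|\alpha_{j}|\geq1$, gives $|F(b)|\lesssim\det(1+|A|)^{-1/2}$. Integration by parts gives $y_{j}F(b)=F(\alpha_{j}v_{j}b-i\partial_{j}b)$. Iterating this identity, we find that
\[
|F(b)|\lesssim\det(1+|A|)^{-1/2}\big(1+|(1+|A|)^{-1}y|\big)^{-M}.
\]
It remains to note that $1+|\alpha_{j}|$ is comparable to the corresponding eigenvalue of $r^{-1}(|H_{\zeta}|+r)$, and that $\la^{n/2}r^{n}\eqsim r^{-n/2}$.
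\end{proof}

\section{Estimates at arbitrary caustics}\label{sec:bounds}

Here we prove \eqref{eq:law}. We first do so up to a factor $\la^{\veps}$, and then remove this factor.

\subsection{Pointwise bounds}

The following proposition is the main step.

\begin{proposition}\label{prop:pointwise}
Let $\veps>0$, and let $Q\subseteq\Rn$ be a cube of side length $r^{2}$. Then, for all $x,y\in Q$,
\begin{align}
\sum_{\zeta\in\Za}|U_{\la}a_{\zeta}(x)|^{2}&\lesssim\La^{\veps}(1+\Ma\rho(y)),\label{eq:square}\\
|U_{\la}a(x)|^{2}&\lesssim\La^{\veps}(1+\Ma\rho(y))^{3/2}.\label{eq:pointwise}
\end{align}
\end{proposition}
\begin{proof}
We may suppose that $\veps<1/2$. Set $\kappa:=r^{-\veps}$. It suffices to prove both estimates with $\La^{\veps}$ replaced by a power of $\kappa$ that depends only on $n$. Let
\[
\Za(x):=\{\zeta\in\Za\mid|T_{\zeta}^{-1}(x-x_{\zeta})|\leq\kappa\}\quad\text{and}\quad S:=\sum_{\zeta\in\Za(x)}\mu_{\zeta}.
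\]
By Lemma \ref{lem:packet} with $M$ large, $\sum_{\zeta\notin\Za(x)}|U_{\la}a_{\zeta}(x)|\lesssim1$. Hence the same lemma and the Cauchy--Schwarz inequality give
\[
\sum_{\zeta\in\Za}|U_{\la}a_{\zeta}(x)|^{2}\lesssim1+S\quad\text{and}\quad|U_{\la}a(x)|^{2}\lesssim1+S\,\#\Za(x).
\]
So it is enough to show that
\begin{equation}\label{eq:two}
S\lesssim\kappa^{3n}\Ma\rho(y)\quad\text{and}\quad\#\Za(x)\lesssim\kappa^{n+1}S^{1/2}.
\end{equation}

For $\zeta\in\Za(x)$, write $x-x_{\zeta}=r|H_{\zeta}|v+r^{2}v$ with $|v|\leq\kappa$, and set
\[
\xi_{\zeta}:=\zeta+r\sgn(H_{\zeta})v,\qquad E_{\zeta}:=r^{2}(|H_{\zeta}|+r)^{-1}B_{1}.
\]
Each $\eta\in E_{\zeta}$ satisfies $|\eta|\leq r$ and $|H_{\zeta}\eta|\leq r^{2}$. Taylor's theorem therefore yields a constant $C_{0}\geq1$ such that
\begin{equation}\label{eq:near}
|\nabla\phi(\xi_{\zeta}+\eta)-x|\leq(C_{0}\kappa r)^{2}\qquad(\eta\in E_{\zeta}).
\end{equation}
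The sets $\xi_{\zeta}+E_{\zeta}$ have measure comparable to $r^{2n}\mu_{\zeta}$. They lie in $B(\zeta,2\kappa r)\subseteq B_{2}$, so each point belongs to $O(\kappa^{n})$ of them. By \eqref{eq:area} and \eqref{eq:near},
\[
r^{2n}S\lesssim\kappa^{n}\int_{B(x,(C_{0}\kappa r)^{2})}\rho\lesssim\kappa^{3n}r^{2n}\Ma\rho(y).
\]
This is the first part of \eqref{eq:two}.

For the second part, let $r':=C_{0}\kappa r\leq1$. For $0\leq k\leq n$, let $\Za_{k}$ consist of those $\zeta\in\Za(x)$ for which exactly $k$ singular values of $D^{2}\phi(\xi_{\zeta})$ are less than $Lr'$. For such $\zeta$ one has $\xi_{\zeta}\in Z_{k}(x,r')$, by \eqref{eq:near}. Since $|\xi_{\zeta}-\zeta|\leq\kappa r$, Lemma \ref{lem:count} gives
\[
\#\Za_{k}\lesssim\kappa^{n}r^{-k-\veps}=\kappa^{n+1}r^{-k}.
\]
On the other hand, if $\zeta\in\Za_{k}$, then $k$ singular values of $H_{\zeta}$ are $O(\kappa r)$ and the others are $O(1)$. Hence $r^{-k}\lesssim\kappa^{n}\mu_{\zeta}$, and
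\[
(\#\Za_{k})^{2}\lesssim\kappa^{n+1}\sum_{\zeta\in\Za_{k}}r^{-k}\lesssim\kappa^{2n+1}S.
\]
Taking square roots and summing over $k$ completes the proof of \eqref{eq:two}.
\end{proof}

Away from the caustic, the same decomposition gives the bound of geometrical optics.

\begin{lemma}\label{lem:away}
If $x\in\Rn$ satisfies $d(x)\geq r^{1/4}$, then $|U_{\la}a(x)|\lesssim1+(\nu(x)\rho(x))^{1/2}$.
\end{lemma}
\begin{proof}
Write $d=d(x)$, let $c>0$ be small, and apply Lemma \ref{lem:packet} with $M=3n$. If $|x-x_{\zeta}|>cd^{2}$, then $|T_{\zeta}^{-1}(x-x_{\zeta})|\gtrsim d^{2}/r\geq r^{-1/2}$. These $\zeta$ contribute $O(1)$ in total.

Suppose that $|x-x_{\zeta}|\leq cd^{2}$. Then $J(\zeta)\geq d/2$, so $\|H_{\zeta}^{-1}\|\lesssim1/d$ and $\tau:=|H_{\zeta}^{-1}(x-x_{\zeta})|\lesssim cd$. For small $c$, the map $h\mapsto h-H_{\zeta}^{-1}(\nabla\phi(\zeta+h)-x)$ is a contraction of $B_{2\tau}$. So there is a $\xi\in\Gamma(x)$ with $|\xi-\zeta|\leq2\tau$, and $J(\xi)\leq J(\zeta)+O(cd)\leq2J(\zeta)$. Since $\sigma_{1}(\zeta)\gtrsim d\geq r$, we obtain
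\[
\mu_{\zeta}\leq2J(\xi)^{-1}\quad\text{and}\quad|T_{\zeta}^{-1}(x-x_{\zeta})|\gtrsim\tau/r\gtrsim|\xi-\zeta|/r.
\]
These $\zeta$ therefore contribute at most a multiple of
\[
\sum_{\xi\in\Gamma(x)}J(\xi)^{-1/2}\sum_{\zeta\in r\Z^{n}}(1+|\xi-\zeta|/r)^{-3n}\lesssim(\nu(x)\rho(x))^{1/2}.\qedhere
\]
\end{proof}

\subsection{The two-thirds law}

We now combine \eqref{eq:pointwise} with the local orthogonality of the wave packets.

\begin{proposition}\label{prop:model}
Suppose that \eqref{eq:hyp} holds. Let $2\leq p<2+\frac43\gamma$, and let $X\subseteq\Rn$ be a ball. Then there exist $C,M\geq0$ such that
\[
\Big\|\sup_{\la\geq1}|U_{\la}a|\Big\|_{L^{p}(X)}\leq C\|a\|_{C^{M}}
\]
for all $a\in C^{\infty}_{c}(B_{1})$.
\end{proposition}
\begin{proof}
Normalize $a$ as in Section \ref{subsec:packets}, and fix $p<p_{1}<2+\frac43\gamma$ and $\veps>0$. Set
\[
U^{*}_{\La}a:=\sup_{\La\leq\la\leq2\La}|U_{\la}a|\quad\text{and}\quad W:=1+\Ma\rho+\Ma\Ma\rho.
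\]

Let $Q$ be a cube of side length $r^{2}$. Fix a Schwartz function $h$ with compact Fourier support such that $|h|\geq1$ on the unit cube, and let $h_{Q}$ be its translate and dilate adapted to $Q$. The Fourier transform of $h_{Q}U_{\la}a_{\zeta}$ is supported within $O(r^{-2})$ of $-\la\zeta$. The points $\la\zeta$ form part of a lattice with spacing $\la r\eqsim r^{-2}$, so these supports have bounded overlap. By Plancherel's theorem and \eqref{eq:square},
\[
\int_{Q}|U_{\la}a|^{2}\lesssim\int|h_{Q}|^{2}\sum_{\zeta\in\Za}|U_{\la}a_{\zeta}|^{2}\lesssim\La^{\veps}\int|h_{Q}|^{2}(1+\Ma\rho)\lesssim\La^{\veps}|Q|\inf_{Q}W
\]
for all $\La/2\leq\la\leq4\La$. Lemma \ref{lem:sup} and \eqref{eq:pointwise} now give
\[
\int_{Q}(U^{*}_{\La}a)^{2}\lesssim\La^{2\veps}|Q|\inf_{Q}W\quad\text{and}\quad\sup_{Q}(U^{*}_{\La}a)^{2}\lesssim\La^{\veps}\inf_{Q}W^{3/2}.
\]
Consequently,
\[
\int_{Q}(U_{\La}^{*}a)^{p_{1}}\lesssim\La^{p_{1}\veps}\int_{Q}W^{s},\qquad s:=1+\tfrac34(p_{1}-2).
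\]
Since $1<s<1+\gamma$, Lemma \ref{lem:density} and the maximal theorem show that $W^{s}$ is locally integrable. Summing over a grid of cubes that covers $X$, we obtain
\begin{equation}\label{eq:dyadic}
\|U^{*}_{\La}a\|_{L^{p_{1}}(X)}\lesssim\La^{\veps}.
\end{equation}

For bounded $\la$ one has $|U_{\la}a|\lesssim1$. Hence Lemma \ref{lem:away} implies that
\[
\sup_{\la\geq1}|U_{\la}a|\lesssim1+(\nu\rho)^{1/2}+\sum_{\La}\ind_{\{d<\La^{-1/12}\}}U^{*}_{\La}a,
\]
where $\La$ runs over the large powers of $2$. By Lemma \ref{lem:density}, $(\nu\rho)^{1/2}\in L^{p}(\Rn)$. By the same lemma, H\"older's inequality and \eqref{eq:dyadic}, the term with index $\La$ has $L^{p}(X)$ norm at most a multiple of $\La^{\veps-\frac{1}{24}(\frac1p-\frac1{p_{1}})}$. For small $\veps$ these bounds are summable.
\end{proof}

We have arrived at the main positive result.

\begin{theorem}\label{thm:main}
Let $\Phi$ be a nondegenerate phase function, and let $q>2$ be such that $J^{1-q/2}$ is integrable near $(x_{0},\theta_{0})$ in $C_{\Phi}$. Then $(x_{0},\theta_{0})$ has a neighborhood $V$ such that
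\[
\sup_{\la\geq1}|I_{\la}a|\in L^{p}(\Rn)
\]
for all $a\in C^{\infty}_{c}(V)$ and $2\leq p<2+\frac23(q-2)$. In particular, \eqref{eq:law} holds.
\end{theorem}
\begin{proof}
Let $\phi$ be as in Lemma \ref{lem:normal}, and set $\gamma:=q/2-1$. Choose a small ball $B$ around $\xi_{0}$ such that $|\det D^{2}\phi|^{-\gamma}$ is integrable on $2B$. Multiplying by a cutoff, we may suppose that $\phi$ is defined on $\Rn$. After a translation and a dilation, $B=B_{1}$ and \eqref{eq:hyp} holds. Since the $I_{\la}a$ are supported in a fixed ball, the statement follows by applying Proposition \ref{prop:model} to each of the amplitudes $b_{j}$ from Lemma \ref{lem:normal}.
\end{proof}

\section{Counterexamples}\label{sec:counter}

In this section we disprove \eqref{eq:question} and show that Theorem \ref{thm:main} is sharp. The base point of each phase function is the origin.

\subsection{A bright spot in the shadow}

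All our lower bounds come from one lemma.

\begin{lemma}\label{lem:spot}
Write $x=(y,w)\in\R^{m}\times\R^{l}$ and $\theta=(s,z)\in\R\times\R^{N-1}$. Let
\[
\Phi(x,\theta)=\tfrac13s^{3}+s|w|^{2}g(z)+y\cdot h(x,\theta),
\]
where $g$ and $h$ are smooth and real near the origin. Let $a\geq0$ be an amplitude supported near the origin, with $a(0)>0$. Then $\|I_{\la}a\|_{L^{p}(\Rn)}\to\infty$ as $\la\to\infty$ whenever
\[
p>\frac{6m+2l}{3N-2}.
\]
\end{lemma}
\begin{proof}
Let $c>0$ be small, and suppose that $|y|\leq c\la^{-1}$ and $|w|\leq c\la^{-1/3}$. Write $b:=|w|^{2}g(z)$. By van der Corput's lemma \cite[Chapter VIII]{Stein93}, for $\psi$ supported in a fixed interval one has
\[
\Big|\int e^{i\la(s^{3}/3+bs)}\psi(s)\ud s\Big|\lesssim\la^{-1/3}\|\psi\|_{C^{1}},
\]
uniformly in $b$. So we may replace $e^{i\la y\cdot h}a(x,\theta)$ by $a(0,\theta)$ in \eqref{eq:I}, at the cost of an error $O((c+\la^{-1/3})\la^{N/2-1/3})$.

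Next, with $\Ai$ the Airy function,
\[
\la^{1/3}\int e^{i\la(s^{3}/3+bs)}a(0,s,z)\ud s=2\pi\Ai(\la^{2/3}b)\,a(0,0,z)+o(1)
\]
as $\la\to\infty$, uniformly in $z$ and in $|b|\leq\la^{-2/3}$. To see this, substitute $s=\la^{-1/3}s'$. One integration by parts shows that the region $|s'|\geq R$ contributes $O(R^{-2})$, both here and in the Airy integral, and on $|s'|\leq R$ the integrand converges uniformly.

Since $\Ai(0)>0$ and $\la^{2/3}b=O(c^{2})$, integration in $z$ gives $|I_{\la}a(x)|\gtrsim\la^{N/2-1/3}$ if $c$ is small and $\la$ is large. This holds on a set of measure comparable to $\la^{-m-l/3}$, and the lemma follows.
\end{proof}

\subsection{Polynomial phases}

The first example below has small dimension. The second is a modification which works for all values of $\pgo$.

\begin{theorem}\label{thm:counter}
The following assertions hold.
\begin{enumerate}
\item The phase function \eqref{eq:example} is nondegenerate, with $\pgo=16/5$ and $p_{c}\leq22/7$. In particular, \eqref{eq:question} fails in every dimension $n\geq5$.
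\item For all integers $k\geq2$ and $l\geq1$, there is a nondegenerate polynomial phase function, with $n=k+l+2$, such that
\[
\pgo=2+\frac{l+1}{k+2}\quad\text{and}\quad p_{c}\leq2+\frac{2(l+2)}{3k+4}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(1): The critical manifold is given by $y_{0}=s^{2}+|w|^{2}$ and $y'=y_{0}z$. So $\Phi$ is nondegenerate, and $(s,z,w)$ are coordinates on $C_{\Phi}$. Moreover, $\partial^{2}_{\theta\theta}\Phi=\diag(2s,y_{0},y_{0})$, so that
\[
J=2|s|(s^{2}+|w|^{2})^{2}.
\]
In polar coordinates in $(s,w)\in\R^{3}$, one sees that $J^{-\gamma}$ is integrable near the origin if and only if $\gamma<1$ and $5\gamma<3$. Hence $\pgo=2+6/5$. Lemma \ref{lem:spot}, with $m=N=3$ and $l=2$, gives $p_{c}\leq22/7$. For $n>5$, add variables on which $\Phi$ does not depend.

(2): Let $y=(y_{*},y_{0},y')\in\R\times\R\times\R^{k}$, $w\in\R^{l}$ and $z=(z_{0},z')\in\R\times\R^{k}$, and set
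\[
\Phi:=\tfrac13s^{3}+s|w|^{2}(1+z_{0})-y_{*}\big(s-\tfrac12|z'|^{2}\big)-y_{0}z_{0}-y'\cdot z'.
\]
The critical manifold is given by $y_{*}=s^{2}+|w|^{2}(1+z_{0})$, $y_{0}=s|w|^{2}$ and $y'=y_{*}z'$. So $\Phi$ is nondegenerate, and $(s,z,w)$ are again coordinates. Now
\[
\partial^{2}_{\theta\theta}\Phi=\begin{pmatrix}2s&|w|^{2}\\|w|^{2}&0\end{pmatrix}\oplus y_{*}I_{k},\qquad J\eqsim|w|^{4}(s^{2}+|w|^{2})^{k}.
\]
Hence $J^{-\gamma}$ is integrable near the origin if and only if $4\gamma<l$ and $(2k+4)\gamma<l+1$. The second condition implies the first, since $k\geq2$ and $l\geq1$. This gives the value of $\pgo$. The bound for $p_{c}$ is Lemma \ref{lem:spot} with $m=N=k+2$.
\end{proof}

\subsection{The wave equation}

One might hope that \eqref{eq:question} at least holds for solutions of the wave equation, where one also integrates in time. This is not the case.

We use null coordinates $(v,t)$, in which $\Box=2\partial_{t}\partial_{v}-\Delta$. Here $\Delta$ is the Laplacian in $(y_{0},y',w)\in\R\times\R^{k}\times\R^{l}$, so the space dimension is $k+l+2$. For $\theta=(s,z)\in\R\times\R^{k}$, set $b:=s-\frac12\sum_{j=1}^{k}jz_{j}^{2}$ and
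\begin{equation}\label{eq:wavephase}
\Phi:=-v+\frac{s^{3}}{3}+\frac{s|w|^{2}}{1+2ts}-y_{0}b-y'\cdot z-\frac{t}{2}(b^{2}+|z|^{2}).
\end{equation}

\begin{theorem}\label{thm:wave}
Let $2\leq l\leq2k-2$. Then \eqref{eq:wavephase} is a nondegenerate phase function, and
\[
\pgo=2+\frac{2(l+3)}{2k+1}\quad\text{and}\quad p_{c}\leq2+\frac{2(l+5)}{3k+1}.
\]
More precisely, let $a\geq0$ be a smooth function of $\theta$, supported near $0$, with $a(0)>0$. Then
\[
u_{\la}:=\la^{(k+1)/2}\int e^{i\la\Phi}(1+2ts)^{-l/2}a(\theta)\ud\theta
\]
satisfies $\Box u_{\la}=0$ near the origin. For $p>2+\frac{2(l+5)}{3k+1}$, the $u_{\la}$ are unbounded in $L^{p}$ on every neighborhood of the origin. In particular, in seven space dimensions ($k=3$, $l=2$) one has $p_{c}\leq17/5<24/7=\pgo$.
\end{theorem}
\begin{proof}
With $\nabla$ the gradient in $(y_{0},y',w)$, one has
\[
2\partial_{t}\Phi\,\partial_{v}\Phi=b^{2}+|z|^{2}+\frac{4s^{2}|w|^{2}}{(1+2ts)^{2}}=|\nabla\Phi|^{2}.
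\]
Also, $A:=(1+2ts)^{-l/2}$ satisfies $2\partial_{v}\Phi\,\partial_{t}A=\frac{2ls}{1+2ts}A=A\Delta\Phi$, and it depends on no space-time variable other than $t$. Hence $\Box(e^{i\la\Phi}A)=0$.

The modulus of $u_{\la}$ does not depend on $v$. Moreover,
\[
\frac{s|w|^{2}}{1+2ts}=s|w|^{2}-t\frac{2s^{2}|w|^{2}}{1+2ts}.
\]
So $\Phi+v$ has the form in Lemma \ref{lem:spot}, with $y=(t,y_{0},y')$, $m=k+2$ and $N=k+1$. Applying that lemma to $u_{\la}$ times a cutoff gives the statements about $u_{\la}$ and $p_{c}$.

It remains to compute $\pgo$. Write $\tilde{w}:=w/(1+2ts)$ and $E:=s^{2}+|\tilde{w}|^{2}$. The critical manifold is given by $y_{0}=E-tb$ and $y'_{j}=(jE-t)z_{j}$. So $\Phi$ is nondegenerate, and $(v,t,s,z,\tilde{w})$ are coordinates on $C_{\Phi}$. There one has
\[
\partial^{2}_{\theta\theta}\Phi=\diag(\tau,E-t,\dots,kE-t)-t\,\partial_{\theta}b\otimes\partial_{\theta}b,\qquad\tau:=2s-\frac{4t(E-s^{2})}{1+2ts}.
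\]
It follows that $J=|\tau\tilde{P}-tP|$, where
\[
P:=\prod_{j=1}^{k}(jE-t)\quad\text{and}\quad\tilde{P}:=P-t\sum_{j=1}^{k}j^{2}z_{j}^{2}\prod_{i\neq j}(iE-t).
\]

Let $0<\gamma<1$. We integrate $J^{-\gamma}$ over a small neighborhood of the origin, using the variables $(s,E)$ in place of $(s,\tilde{w})$. Then $|s|\leq E^{1/2}$, and $\mathrm{d}\tilde{w}$ becomes a multiple of $(E-s^{2})^{l/2-1}\ud E\leq E^{l/2-1}\ud E$. For fixed $(E,t,z)$, the quantities $P$ and $\tilde{P}$ are constant and $\partial_{s}\tau\geq1$. Hence
\[
\int_{|s|\leq E^{1/2}}J^{-\gamma}\ud s\lesssim|\tilde{P}|^{-\gamma}E^{(1-\gamma)/2}.
\]
As a function of $(E,t)$, $\tilde{P}$ is homogeneous of degree $k$. For $z=0$ its zeros on the unit circle are simple, so $\int_{S^{1}}|\tilde{P}|^{-\gamma}\lesssim1$ uniformly for small $z$. In polar coordinates in $(E,t)$, we are left with
\[
\int_{0}^{1}\varrho^{(l-1-\gamma)/2-k\gamma}\varrho\ud\varrho,
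\]
which is finite if $(2k+1)\gamma<l+3$. Since $l+3\leq2k+1$, every such $\gamma$ is indeed less than $1$.

Conversely, $J\lesssim E^{k+1/2}$ where $|t|\leq E$. So the integral of $J^{-\gamma}$ dominates that of $E^{1-(k+1/2)\gamma}$ over a neighborhood of $0$ in $(s,\tilde{w})\in\R^{l+1}$. This diverges if $(2k+1)\gamma\geq l+3$.
\end{proof}

\begin{remark}
The central ray in Theorem \ref{thm:wave} is given by $v=0$, $s=0$, $z=0$ and $\tilde{w}=0$, and along it $J=|t|^{k+1}$. So, for $t<0$, the nearby rays are those of an analytic solution of the eikonal equation. The example thus arises from the focusing of an ordinary oscillatory wave, which is the situation considered in \cite{JMR00}.
\end{remark}

\begin{corollary}\label{cor:sharp}
Let $q>2$ and $p>2+\frac23(q-2)$. Then there is a nondegenerate polynomial phase function with $\pgo>q$ and $p_{c}<p$. If $q<4$, then there is also such a phase function of the form \eqref{eq:wavephase}.
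\end{corollary}
\begin{proof}
Take $l=\lceil(q-2)(k+2)\rceil$ in Theorem \ref{thm:counter}, and $l=\lceil(q/2-1)(2k+1)\rceil$ in Theorem \ref{thm:wave}. In both cases $\pgo>q$, and the upper bound for $p_{c}$ tends to $2+\frac23(q-2)$ as $k\to\infty$.
\end{proof}

\subsection{Hypersurfaces}

We conclude with the consequences for the maximal function \eqref{eq:Randol}.

\begin{corollary}\label{cor:Randol}
The following assertions hold.
\begin{enumerate}
\item Let $S\subseteq\R^{n+1}$ be a smooth hypersurface, and let $q>2$ be such that $|K|^{1-q/2}\in L^{1}_{\mathrm{loc}}(S)$. Then $\mathcal{R}\psi\in L^{p}(S^{n})$ for all $\psi\in C^{\infty}_{c}(S)$ and $2\leq p<2+\frac23(q-2)$.
\item For each $22/7<p<16/5$, there exist an analytic hypersurface $S\subseteq\R^{6}$ and a $\psi\in C^{\infty}_{c}(S)$ such that $|K|^{1-p/2}\in L^{1}(S)$ but $\mathcal{R}\psi\notin L^{p}(S^{5})$.
\item For all $q>2$ and $p>2+\frac23(q-2)$, the conclusion of (1) fails for some $n$ and some analytic $S$ with $|K|^{1-q/2}\in L^{1}(S)$.
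\end{enumerate}
\end{corollary}
\begin{proof}
Suppose that $S$ is the graph of $\phi$ over a small ball. Then $|K|\eqsim|\det D^{2}\phi|$. For $\omega=(x,-1)/(1+|x|^{2})^{1/2}$ with $x$ in a bounded set, one has
\begin{equation}\label{eq:graph}
\mathcal{R}\psi(\omega)\eqsim\sup_{\la>0}|U_{\la}b(x)|,
\end{equation}
where $b$ is $\psi$ times the area element. For $-\omega$, replace $b$ by $\overline{b}$. If the bounded set is large enough, then for the remaining directions the phase has no critical points and $\mathcal{R}\psi$ is bounded. So (1) follows from Proposition \ref{prop:model}, by a partition of unity.

For (2) and (3), apply Lemma \ref{lem:normal} to the phase $\Phi$ from Theorem \ref{thm:counter}(1) or Corollary \ref{cor:sharp}, respectively. Let $S$ be the graph of the resulting analytic function $\phi$ over the interior of $2B$, for a small ball $B$ around $\xi_{0}$. Then $K$ has the required integrability. Let $V$ be as in Lemma \ref{lem:normal}, and let $X$ be a ball containing its projection to $\Rn$.

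Suppose that $\mathcal{R}\psi\in L^{p}(S^{n})$ for all $\psi\in C^{\infty}_{c}(S)$. By \eqref{eq:graph} and the uniform boundedness principle, there is an $M$ such that $\sup_{\la\geq1}\|U_{\la}b\|_{L^{p}(X)}\lesssim\|b\|_{C^{M}}$ for all smooth $b$ supported in $B$. Lemma \ref{lem:normal} then gives $p_{c}\geq p$, which is a contradiction.
\end{proof}

\appendix

\section{Suprema over the frequency}\label{sec:sup}

The lemma below says that a supremum in $\la$ over a dyadic interval costs only an arbitrarily small power. It is needed for the maximal estimates, but not for \eqref{eq:law} itself.

We use one external result. By \cite{CLR00}, the volumes of the members of a semialgebraic family of bounded sets form a function of the parameters that is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. Let $(V_{\alpha})_{\alpha}$ be a definable family of functions on $\R$, and let $M\geq1$. By cell decomposition \cite{DriesMiller96}, there are finite sets $\Sigma_{\alpha}$ of uniformly bounded cardinality with the following property. On each interval of $\R\setminus\Sigma_{\alpha}$, the function $V_{\alpha}$ is $C^{M+1}$, and none of $V_{\alpha}',\dots,V_{\alpha}^{(M+1)}$ changes sign.

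\begin{lemma}\label{lem:sup}
Let $\veps>0$, and let $\phi$ and $a$ be as in Sections \ref{subsec:count} and \ref{subsec:packets}. Then, for all $x\in\Rn$ and $\La\geq2$,
\[
\sup_{\La\leq\la\leq2\La}|U_{\la}a(x)|^{2}\lesssim1+\La^{\veps}\fint_{\La/2}^{4\La}|U_{\la}a(x)|^{2}\ud\la.
\]
\end{lemma}
\begin{proof}
Write $f(\xi):=\phi(\xi)-x\cdot\xi$, and fix $\beta\in C^{\infty}_{c}(1/2,4)$ with $\beta=1$ on $[1,2]$. Set $F(\la):=\beta(\la/\La)\int e^{i\la f}a$, so that
\[
\widehat{F}(t)=\int\La\widehat{\beta}\big(\La(t-f(\xi))\big)a(\xi)\ud\xi.
\]
We claim that there is a set $E\subseteq\R$ with $|E|\lesssim\La^{2\veps-1}$ and $\|\widehat{F}\|_{L^{1}(\R\setminus E)}\lesssim\La^{-n}$. Granting this, the Cauchy--Schwarz inequality and Plancherel's theorem give
\[
\|F\|_{\infty}\leq\|\widehat{F}\|_{1}\lesssim\La^{\veps-1/2}\|F\|_{2}+\La^{-n},
\]
which is the required estimate with $2\veps$ in place of $\veps$.

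To prove the claim, we may suppose that $a$ is real-valued. Divide $[-1,1]^{n}$ into $O(\La^{\veps})$ cubes $R$ of side length comparable to $\La^{-\veps/n}$. On each $R$, replace $f$ and $a$ by Taylor polynomials $f_{R}$ and $a_{R}$ of a degree depending only on $n$ and $\veps$, with errors $O(\La^{-n-1})$. This changes $\widehat{F}$ by $O(\La^{-n})$ in $L^{1}(\R)$. The contribution of $R$ is then
\[
g_{R}(t)=\La^{2}\int_{\R}\widehat{\beta}\,'\big(\La(t-s)\big)V(s)\ud s,\qquad V(s):=\int_{R\cap\{f_{R}\leq s\}}a_{R}(\xi)\ud\xi.
\]
Note that $|V|\lesssim1$. Also, $V(s)$ is the difference of the volumes of two bounded semialgebraic subsets of $\R^{n+1}$, which depend semialgebraically on $s$, on $R$ and on the coefficients of $f_{R}$ and $a_{R}$. For a large $M$, let $\Sigma_{R}$ be a nonempty finite set associated with $V$ as above. Its cardinality is bounded in terms of $n$, $\veps$ and $M$.

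Let $\delta(t):=\dist(t,\Sigma_{R})$. For $1\leq j\leq M$, the function $|V^{(j)}|$ is monotone on each interval of $\R\setminus\Sigma_{R}$. So $|V^{(j)}|\geq|V^{(j)}(t)|$ on an interval of length $\delta(t)/2$ with endpoint $t$. Integrating over this interval and using induction on $j$, we get
\[
|V^{(j)}(t)|\lesssim\delta(t)^{-j}\qquad(0\leq j\leq M).
\]
It follows that, for all $s\in\R$, $V(s)$ differs from the Taylor polynomial of $V$ at $t$ of degree $M-1$ by $O((|s-t|/\delta(t))^{M})$. All moments of $\widehat{\beta}\,'$ vanish, since $\beta=0$ near the origin. Hence $|g_{R}(t)|\lesssim\La(\La\delta(t))^{-M}$, and
\[
\int_{\{\delta\geq\La^{\veps-1}\}}|g_{R}(t)|\ud t\lesssim\La^{-\veps(M-1)}.
\]
The claim follows if $M$ is large, with $E$ the union of the $\La^{\veps-1}$-neighborhoods of the sets $\Sigma_{R}$.
\end{proof}

\end{document}
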